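\documentclass{amsart}
\usepackage{amssymb,amsmath}

\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator*{\osc}{osc}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\ep{\varepsilon}
\def\bA{\mathbf{A}}
\def\bg{\mathbf{g}}
\def\bgamma{\boldsymbol{\gamma}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Non-uniqueness of Ricci flow]{Non-uniqueness of Ricci flow for large perturbations of Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53E20, 35A02, 35B27}
\keywords{Ricci flow, non-uniqueness, rough initial data, laminates.}

\begin{abstract}
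We study the Ricci-DeTurck flow for measurable initial metrics which are uniformly equivalent to the Euclidean metric. This problem is known to be well posed for small perturbations. We show that, in every dimension $n\geq3$, uniqueness fails for large ones: two non-isometric solutions can start from the same metric, although both exist for all times, stay uniformly equivalent to the Euclidean metric, have curvature at most $\ep/t$, and converge to Euclidean space. More generally, any finite collection of smooth solutions on a torus can be approximated by solutions which share one initial metric. In dimension two, uniqueness holds without any smallness assumption.
\end{abstract}

\maketitle

\section{Introduction}
Let $M$ be $\R^n$ or a flat $n$-torus, with Euclidean metric $h$. We consider Ricci flow, $\partial_tg=-2\Ric$, for initial metrics on $M$ which are only bounded and measurable. As is customary for such data, we work with the Ricci-DeTurck flow, or $h$-flow,
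\begin{equation}\label{hflow}
\partial_tg_{ij}=-2R_{ij}+\nabla_iV_j+\nabla_jV_i,\qquad V^k=g^{rs}\Gamma^k_{rs}.
\end{equation}

Schn\"urer, Schulze and Simon \cite{SSS} proved that \eqref{hflow} has a solution for all times if the initial metric is $C^0$-close to $h$, and that this solution converges to $h$ if the perturbation decays at infinity. They left open whether solutions are determined by their initial metric. Koch and Lamm \cite{KL} then obtained existence for perturbations which are small in $L^\infty$, together with uniqueness in a small ball of a scale-invariant space $X_\infty$. Neckpinches show that some smallness is needed for long time existence. Here we show that it is also needed for uniqueness, precisely when $n\geq3$.

\begin{definition}
A metric $g$ is \emph{$\Lambda$-fair} if $\Lambda^{-1}h\leq g\leq\Lambda h$. A smooth metric on $M$, or a smooth family of metrics on a compact time interval, is \emph{regular} if it is $\Lambda$-fair for some $\Lambda$ and each of its derivatives is bounded.

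A \emph{uniformly Euclidean solution with initial metric $g_0$} is a smooth solution $g$ to \eqref{hflow} on $M\times(0,T]$ or $M\times(0,\infty)$ which is $\Lambda$-fair for some $\Lambda$, satisfies $\sup t^{k/2}|\partial^kg|<\infty$ for all $k\geq1$, and converges to $g_0$ almost everywhere as $t\searrow0$.
\end{definition}

Such a solution attains $g_0$ in $L^p_{loc}$ for all $p<\infty$. If it is defined on $\R^n\times(0,\infty)$, then $g-h$ lies in the space $X_\infty$ of Koch and Lamm, see Lemma \ref{carleson}. Our first result is the following.

\begin{theorem}\label{thm one}
There is an absolute constant $\Lambda$ with the following property. For every $n\geq3$ and $\ep>0$ there is a measurable $\Lambda$-fair metric $g_0$ on $\R^n$, equal to $h$ outside the unit ball and locally constant on an open set of full measure, which is the initial metric of two $\Lambda$-fair uniformly Euclidean solutions $g^1,g^2$ on $\R^n\times(0,\infty)$ such that
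\begin{enumerate}
\item[(i)] $|\partial g^j|^2+|\partial^2g^j|+|\Rm(g^j)|\leq\ep/t$ for all $t>0$,
\item[(ii)] $g^j(t)\to h$ uniformly with all derivatives as $t\to\infty$,
\item[(iii)] $(\R^n,g^1(t))$ and $(\R^n,g^2(t))$ are not isometric for any $t>0$.
\end{enumerate}
\end{theorem}

This follows from our main theorem, according to which the solutions can be prescribed almost freely.

\begin{theorem}\label{thm main}
Let $n\geq3$, $m\geq2$ and $\Lambda_0\geq1$. There is $\Lambda=\Lambda(n,m,\Lambda_0)$ such that the following holds. Let $\bar g^1,\ldots,\bar g^m$ be regular $\Lambda_0$-fair solutions to \eqref{hflow} on $M\times[0,T]$. Assume that their initial metrics agree outside $W$, where $W$ is an open ball if $M=\R^n$, and $W=M$ if $M$ is a torus.

Then for every $\ep>0$ there are $\Lambda$-fair uniformly Euclidean solutions $g^1,\ldots,g^m$ on $M\times(0,T]$, all with the same initial metric $g_0$, such that
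\begin{enumerate}
\item[(i)] $|g^j-\bar g^j|\leq\ep$ on $M\times[\ep,T]$,
\item[(ii)] $t^{1/2}|\partial(g^j-\bar g^j)|+t|\partial^2(g^j-\bar g^j)|\leq\ep$ on $M\times(0,T]$,
\item[(iii)] $g^j$ is the limit, uniformly on $M\times[t,T]$ for each $t>0$, of regular $\Lambda$-fair solutions whose initial metrics differ from $g_0$ only on subsets of $W$ with measure tending to zero.
\end{enumerate}
The metric $g_0$ equals $\bar g^j(0)$ outside $W$ and is locally constant on an open subset of $W$ of full measure.
\end{theorem}

By (iii), approximation by smooth initial metrics does not single out one of these solutions. On a torus, the initial metric does not even determine the limit as $t\to\infty$, or the volume of that limit.

\begin{corollary}\label{cor torus}
Let $A^1,\ldots,A^m$ be constant metrics on a torus of dimension $n\geq3$, and let $\ep>0$. There are uniformly Euclidean solutions $g^1,\ldots,g^m$, defined for all $t>0$ and with the same initial metric, such that $g^j(t)$ converges as $t\to\infty$ to a constant metric within distance $\ep$ of $A^j$.
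\end{corollary}

\textbf{Outline.}
If an initial metric oscillates rapidly, the flow quickly replaces it by a nonlinear average. For a large class of \emph{laminates}, that is, metrics which oscillate in one direction, we compute this average exactly. Indeed, any two constant diagonal metrics are joined, for each coordinate direction, by a curve on which \eqref{hflow} reduces to a scalar diffusion equation in divergence form. So we may replace a point of such a curve by a fine mixture of its endpoints, and the solution hardly changes after a short initial layer.

We do this for two solutions at once, with the same layers. A pair of constant metrics is then split into two new pairs. The key step is to find a finite system of such splittings in which every pair eventually leads to a pair of equal metrics. Since the system is finite, all metrics in it are uniformly equivalent. Its construction rests on a cycle of five splittings which shrinks the difference of two metrics by a factor close to $1/\sqrt2$. This cycle needs three dimensions.

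We then carry out the splittings on finer and finer scales. The set on which the two initial metrics differ shrinks to a null set, while the two solutions stay apart. After subdividing the curves, each laminate has small amplitude, and this gives the small curvature bound.

\begin{remark}
We do not determine the smallest $\Lambda$ for which uniqueness fails. Initial metrics are attained as tensors, as in \cite{KL}; we make no claim about the limits of the distance functions of $g^j(t)$ as $t\searrow0$.
\end{remark}

The restriction on the dimension is sharp. From the work of Topping and Yin \cite{TY2} we deduce in Appendix \ref{2d sec}:

\begin{theorem}\label{thm 2d}
For $n=2$, two uniformly Euclidean solutions on $M\times(0,T]$ with the same initial metric coincide.
\end{theorem}

The study of \eqref{hflow} for continuous metrics goes back to Simon \cite{Simon}. Results for small perturbations of curved backgrounds can be found in \cite{BG,CW,CLL}. For smooth complete initial metrics, Chen and Zhu \cite{CZ} proved uniqueness among flows of bounded curvature. Huang and Peng \cite{HP} removed the curvature assumption on the flow when the initial Ricci curvature and injectivity radius have lower bounds. For singular initial data, Flower, Lee and Schulze \cite{FLS} proved uniqueness among flows with $|\Rm|\leq c/t$ and non-negative sectional curvature.

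In the other direction, Angenent and Knopf \cite{AK} found distinct expanding solitons coming out of one cone over a product of spheres, in dimensions $n\geq5$. Flows out of cones which are not self-similar are constructed in \cite{DOS}. Topping and Yin \cite{TY1} showed that a flow on a surface is not determined by its initial distance function. We know of no earlier example of non-uniqueness among uniformly Euclidean solutions. The closest analogue of Theorem \ref{thm one} is the result of Coiculescu and Palasek \cite{CP} for the Navier-Stokes equations with large data in $BMO^{-1}$, which has a different mechanism. Our use of laminates of infinite order is borrowed from convex integration, see M\"uller and \v Sver\'ak \cite{MS}, and the separation of scales from reiterated homogenization \cite{BLP}. Ricci flows depending on one space variable were studied, for instance, by Lott and \v Se\v sum \cite{LS}.

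Sections \ref{nota sec} and \ref{evol sec} contain notation and evolution equations, and Section \ref{int sec} the a priori estimates. Laminates are treated in Section \ref{lam sec}. Section \ref{split sec}, which is purely finite-dimensional, provides the system of splittings. We prove Theorem \ref{thm main} in Section \ref{constr sec}, and Theorem \ref{thm one} and Corollary \ref{cor torus} in Section \ref{conv sec}.

\section{Notation}\label{nota sec}
Tensors on a torus are identified with periodic tensors on $\R^n$. We write $\partial$ for spatial partial derivatives, $|\cdot|$ for the Euclidean norm of a tensor, and $|U|$ for the Lebesgue measure of a set $U$. Balls and cubes are Euclidean, and cubes in a torus are embedded. The standard basis of $\R^n$ is $e_1,\ldots,e_n$. The set of constant metrics is denoted by $\mathcal P$. The letter $c$ stands for constants which may change from line to line.

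The oscillation of a map is the diameter of its image. For a family of metrics $g$ we put
$$\omega(g,t):=\sup_{x\in\R^n}\ \osc_{B_{\sqrt t}(x)\times[t/2,t]}g.$$
A tuple $\bA=(A^1,\ldots,A^m)\in\mathcal P^m$ is called \emph{merged} if $A^1=\ldots=A^m$.

\section{Evolution Equations}\label{evol sec}
Equation \eqref{hflow} involves $h$ only through its connection. It is therefore invariant under affine changes of coordinates, and also under $g(x,t)\mapsto g(Nx,N^2t)$. By \cite[Lemma 2.1]{Shi} it has the form
\begin{equation}\label{parabolic}
\partial_tg=g^{ab}\partial_a\partial_bg+F(g,\partial g),
\end{equation}
where $F$ is a quadratic form in $\partial g$ with coefficients depending smoothly on $g$.

If $\Phi_t$ is the flow of $-V$, then $\tilde g(t)=\Phi_t^*g(t)$ is a Ricci flow. As $\Delta_g=g^{ab}\partial_a\partial_b-V^k\partial_k$, every function $f$ satisfies
\begin{equation}\label{heat}
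(\partial_t-\Delta_{\tilde g})(f\circ\Phi_t)=\big(\partial_tf-g^{ab}\partial_a\partial_bf\big)\circ\Phi_t .
\end{equation}
In particular, the components of $\Phi_t$ solve the heat equation. For two solutions $f_1,f_2$ of the heat equation along a Ricci flow, Bochner's formula reads $(\partial_t-\Delta)\langle\nabla f_1,\nabla f_2\rangle=-2\langle\nabla^2f_1,\nabla^2f_2\rangle$. Since $\nabla_a\nabla_bx^k=-\Gamma^k_{ab}$, equation \eqref{hflow}, written for the inverse metric, is
\begin{equation}\label{inverse}
\partial_tg^{kl}=g^{ab}\partial_a\partial_bg^{kl}-2g^{ap}g^{bq}\Gamma^k_{ab}\Gamma^l_{pq}.
\end{equation}

Now let $g=\sum_je^{2X_j}(dx^j)^2$, where $X=(X_1,\ldots,X_n)$ depends only on $t$ and one coordinate $x^i$. Put $\alpha=X_i$ and $u=X-\alpha e_i$, and denote $\partial_i$ by a prime. The non-zero Christoffel symbols are
$$\Gamma^i_{ii}=\alpha',\qquad\Gamma^i_{jj}=-e^{2X_j-2\alpha}X_j',\qquad\Gamma^j_{ij}=\Gamma^j_{ji}=X_j'\qquad(j\neq i).$$
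Both sides of \eqref{inverse} vanish for $k\neq l$, and the remaining equations become
\begin{equation}\label{1d}
\partial_t\alpha=e^{-2\alpha}\big(\alpha''-(\alpha')^2+|u'|^2\big),\qquad\partial_tu=e^{-2\alpha}u''.
\end{equation}
This system is invariant under all rotations of $u\in e_i^\perp$. We will exploit this symmetry, which does not come from changes of coordinates.

\section{Interior Estimates and Stability}\label{int sec}
\begin{lemma}\label{interior}
There is $\eta_0=\eta_0(n,\Lambda)>0$ such that a smooth $\Lambda$-fair solution to \eqref{hflow} on $B_r(x)\times[t-r^2/2,t]$ with oscillation at most $\eta\leq\eta_0$ satisfies
$$|\partial^kg|(x,t)\leq c(n,\Lambda,k)\,\eta^{1/2}r^{-k}\qquad\text{for all }k\geq1.$$
\end{lemma}
\begin{proof}
We may assume that $r=1$. Change coordinates linearly so that $g(x,t)=h$. By \cite[Corollary 5.4]{SSS}, a solution which is $\ep(n)$-close to $h$ on $B_R\times(0,\gamma(n)R^2)$ satisfies $|\partial^kg|\leq c(n,k)t^{-k/2}$ on $B_{R/2}\times(0,\gamma(n)R^2)$. This bounds all derivatives of $g(t)$ on a ball of controlled radius around $x$. Interpolation with the bound $|g-h|\leq c\eta$ gives the claim.
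\end{proof}

By standard parabolic theory \cite{LSU}, a regular initial metric has a regular solution for a short time. It can be continued as long as it stays uniformly fair and its spatial derivatives stay bounded. The next lemma shows in particular that regular solutions are unique, so periodicity is preserved.

\begin{lemma}\label{stability}
(a) Given $n,\Lambda,K,T$ and $\delta>0$, there is $\sigma>0$ such that the following holds. Let $G$ be a regular $\Lambda$-fair family on $\R^n\times[0,T']$, $T'\leq T$, with
$$|\partial G|+|\partial^2G|\leq K,\qquad|\partial_tG-G^{ab}\partial_a\partial_bG-F(G,\partial G)|\leq\sigma.$$
If $g_0$ is regular and $|g_0-G(0)|\leq\sigma$, then the regular solution $g$ with $g(0)=g_0$ exists on $[0,T']$, and $|g-G|\leq\delta$.

(b) There is $\eta_1=\eta_1(n,\Lambda)>0$ with the following property. If $A\in\mathcal P$ is $\Lambda$-fair and $g_0$ is regular with $|g_0-A|\leq\eta_1$, then the solution exists for all times and $\sup|g(t)-A|$ is non-increasing.
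\end{lemma}
\begin{proof}
Put $k=g-G$. For small $\eta_1$, the metric $g$ is $2\Lambda$-fair as long as $|k|\leq2\eta_1$. Then \eqref{parabolic} gives
$$|\partial_tk-g^{ab}\partial_a\partial_bk|\leq c_0|\partial k|^2+c_1(|\partial k|+|k|)+\sigma,$$
with $c_0=c_0(n,\Lambda)$ and $c_1=c_1(n,\Lambda,K)$. If also $8c_0\eta_1\leq\Lambda^{-1}$, we obtain
\begin{align*}
(\partial_t-g^{ab}\partial_a\partial_b)|k|^2&\leq-\Lambda^{-1}|\partial k|^2+2|k|\big(c_0|\partial k|^2+c_1|\partial k|+c_1|k|+\sigma\big)\\
&\leq c|k|^2+\sigma^2.
\end{align*}
The maximum principle for bounded functions yields $|k|^2\leq(1+T)e^{cT}\sigma^2$. So for small $\sigma$ we have $|k|\leq\min\{\delta,\eta_1\}$ as long as the solution exists.

We may assume that $4\eta_1\leq\eta_0(n,2\Lambda)$. Since $G$ is uniformly continuous, Lemma \ref{interior} applies on cylinders of a fixed radius and bounds all derivatives of $g$ away from $t=0$. Hence the solution exists up to time $T'$. In case (b) we take $G\equiv A$. The terms with $c_1$ and $\sigma$ are then absent, and $|k|^2$ is a subsolution.
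\end{proof}

\section{Laminates}\label{lam sec}
\begin{definition}\label{segment}
Let $\xi\neq0$ be a constant covector. A curve $\gamma:[0,1]\to\mathcal P$ is a \emph{$\xi$-segment} if there are linear coordinates $x^1,\ldots,x^n$, an index $i$ with $dx^i=\xi$, and a unit vector $\nu\in\R^n$ orthogonal to $e_i$, such that
$$\gamma(s)=\sum_je^{2X_j(s)}(dx^j)^2,\qquad X(s)-X(0)\in\spn(e_i,\nu),$$
and both $p(s)=\exp\langle X(s),e_i+\nu\rangle$ and $q(s)=\exp\langle X(s),e_i-\nu\rangle$ are affine functions of $s$.
\end{definition}

A constant curve is a $\xi$-segment for every $\xi$. An affinely reparametrized piece of a $\xi$-segment is again a $\xi$-segment.

\begin{lemma}\label{exact}
Let $\gamma$ be a $\xi$-segment and $a=1/(pq)$. For smooth $S_0:\R/\Z\to[0,1]$, the problem
\begin{equation}\label{scalar}
\partial_\tau S=\partial_y\big(a(S)\,\partial_yS\big),\qquad S(\cdot,0)=S_0,
\end{equation}
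has a smooth solution $S:\R/\Z\times[0,\infty)\to[0,1]$, and $\gamma(S(\xi\cdot x,t))$ solves \eqref{hflow}. As $\tau\to\infty$, $S$ converges uniformly to the mean value of $S_0$. If $S_0$ depends smoothly on a parameter in a compact cube, then so does $S$, and the convergence is uniform in the parameter.
\end{lemma}
\begin{proof}
Equation \eqref{scalar} is scalar and uniformly parabolic, so existence and smooth dependence are classical \cite{LSU}. The maximum principle gives $0\leq S\leq1$. It also bounds $f=a(S)\partial_yS$, as $\partial_\tau f=\partial_y(a(S)\partial_yf)$. The mean value $\bar S$ is preserved. By Poincar\'e's inequality, $\int(S-\bar S)^2$ decays exponentially, at a rate depending only on $\min a$. Together with the gradient bound, this gives the asserted convergence.

Along $\gamma$ we have $u=u_0+r\nu$ with a constant $u_0\perp\nu$. Thus \eqref{1d} reduces to
$$\partial_t\alpha=e^{-2\alpha}\big(\alpha''-(\alpha')^2+(r')^2\big),\qquad\partial_tr=e^{-2\alpha}r''.$$
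Here $p=e^{\alpha+r}$, $q=e^{\alpha-r}$ and $a=e^{-2\alpha}$. We compute
$$\frac{(ap')'}p=a\big(\alpha''+r''-(\alpha')^2+(r')^2\big),\qquad\frac{(aq')'}q=a\big(\alpha''-r''-(\alpha')^2+(r')^2\big).$$
So the system is equivalent to $\partial_tp=(ap')'$ and $\partial_tq=(aq')'$. Both equations follow from \eqref{scalar}, because $p$ and $q$ are affine in $S$.
\end{proof}

Next we show that a fine laminate with nearly the correct average can be inserted into an initial metric with little effect on the solution.

\begin{lemma}\label{insert}
Let $g$ be a regular solution on $M\times[0,T]$ and $\delta>0$. There is $\sigma>0$ such that the following holds. Let $\rho>0$, let $Q_1,\ldots,Q_L\subset M$ be disjoint closed cubes, let $\xi_1,\ldots,\xi_L$ be constant covectors, and let $H_l:Q_l\times\R/\Z\times[0,\infty)\to\mathcal P$ be smooth maps such that
\begin{enumerate}
\item[(a)] for each $x\in Q_l$, the map $(z,\tau)\mapsto H_l(x,\xi_l\cdot z,\tau)$ solves \eqref{hflow} on $\R^n\times[0,\infty)$ and has oscillation at most $\rho$,
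\item[(b)] $H_l(x,\cdot,\cdot)\equiv g(x,0)$ for $x$ near $\partial Q_l$,
\item[(c)] $\limsup_{\tau\to\infty}\sup_{x,y}|H_l(x,y,\tau)-g(x,0)|<\sigma$.
\end{enumerate}
Let $g_N(x,0)=H_l(x,N\xi_l\cdot x,0)$ on $Q_l$, and $g_N(x,0)=g(x,0)$ elsewhere. Then, for all large $N$, the regular solution $g_N$ with this initial metric exists on $[0,T]$, and
\begin{enumerate}
\item[(i)] $|g_N-g|\leq\delta$ on $M\times[\delta,T]$ and on $(M\setminus\bigcup_lQ_l)\times[0,T]$,
\item[(ii)] each value of $g_N$ is within distance $\delta$ of a value of $g$ or of some $H_l$,
\item[(iii)] $\omega(g_N,t)\leq\max\{\omega(g,t),\rho\}+3\delta$ for all $t\in(0,T]$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{stability} we can choose $\sigma$ so that a regular solution which is within distance $2\sigma$ of $g$ at some time $t_0$ exists on $[t_0,T]$ and stays within distance $\delta$ of $g$ there. By (c), there is $\tau_0>0$ with $|H_l(x,y,\tau_0)-g(x,0)|\leq\sigma$ for all $l,x,y$. Put $t_0=\tau_0/N^2$ and
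$$G_N(x,t)=\begin{cases}H_l(x,N\xi_l\cdot x,N^2t)&\text{if }x\in Q_l,\\ g(x,0)&\text{otherwise.}\end{cases}$$
This family is regular by (b).

In the variables $z=Nx$ and $\tau=N^2t$, it is given by $H_l(z/N,\xi_l\cdot z,\tau)$ and $g(z/N,0)$ respectively. For $0\leq\tau\leq2\tau_0$, its fairness constant and its first two derivatives in $z$ are bounded independently of $N$. By (a), it solves \eqref{parabolic} up to terms in which at least one derivative falls on the argument $z/N$. These terms are $O(1/N)$. Lemma \ref{stability}, applied in the variables $(z,\tau)$, shows that $g_N$ exists on $[0,2t_0]$ for large $N$ and that
\begin{equation}\label{layer}
\sup_{M\times[0,2t_0]}|g_N-G_N|\to0\qquad\text{as }N\to\infty.
\end{equation}
Also $g(t)\to g(0)$ uniformly as $t\searrow0$. Hence $|g_N(t_0)-g(t_0)|\leq2\sigma$ for large $N$. So $g_N$ exists on $[0,T]$, and
\begin{equation}\label{after}
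|g_N-g|\leq\delta\qquad\text{on }M\times[t_0,T].
\end{equation}

Claims (i) and (ii) follow from \eqref{layer} and \eqref{after}. For $t\geq2t_0$, (iii) follows from \eqref{after}. For $t\leq2t_0$, the ball $B_{\sqrt t}(x)$ has radius $O(1/N)$. Freezing the first argument of $H_l$ or $g(\cdot,0)$ at $x$ therefore changes $G_N$ by $O(1/N)$ on this ball. Thus $\omega(G_N,t)\leq\rho+O(1/N)$, and (iii) follows from \eqref{layer}.
\end{proof}

\section{Splitting of Constant Metrics}\label{split sec}
\begin{definition}
An \emph{edge} is a curve $\bgamma=(\gamma^1,\ldots,\gamma^m):[0,1]\to\mathcal P^m$ whose components are $\xi$-segments for one and the same $\xi$. For $0<\theta<1$ we say that $\bgamma(\theta)$ \emph{splits} into $\bgamma(0)$ and $\bgamma(1)$.

A \emph{scheme} is a finite set of vertices $v$, each carrying a tuple $\bA_v\in\mathcal P^m$. Some vertices are called \emph{terminal}, and these carry merged tuples. Every other vertex $v$ has two successors $v_0,v_1$, an edge $\bgamma_v$, and a number $\theta_v\in(0,1)$ with
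$$\bgamma_v(0)=\bA_{v_0},\qquad\bgamma_v(\theta_v)=\bA_v,\qquad\bgamma_v(1)=\bA_{v_1}.$$
We require that from each vertex some chain of successors leads to a terminal vertex.
\end{definition}

Cycles of successors are allowed, and they are essential. The goal of this section is the following result.

\begin{theorem}\label{scheme thm}
Let $n\geq3$ and $m\geq2$. There is $\Lambda_1=\Lambda_1(n,m,\Lambda_0)\geq\Lambda_0$ with the following property. For every tuple $\bA$ of $\Lambda_0$-fair constant metrics and every $\rho>0$, there is a scheme with a vertex carrying $\bA$, such that each component of each edge consists of $\Lambda_1$-fair metrics and has oscillation at most $\rho$.

If $m=2$, $A^1=h$ and $|A^2-h|\leq\frac12$, then $\Lambda_1$ can be taken to be an absolute constant.
\end{theorem}

We begin with pairs of diagonal metrics. Fix linear coordinates. For $X,D\in\R^n$ write
$$[X,D]:=\Big(\sum_je^{2X_j}(dx^j)^2,\ \sum_je^{2(X_j+D_j)}(dx^j)^2\Big).$$
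We call $X$ the \emph{base} and $D$ the \emph{difference} of this pair.

\begin{lemma}\label{split}
Let $\nu\perp e_i$ be a unit vector, $\Pi=\spn(e_i,\nu)$ and $\ell_\pm=\langle\,\cdot\,,e_i\pm\nu\rangle$. Assume that $D_0-D$ and $D_1-D$ lie in $\Pi$, and that there are $\pi_+,\pi_-\in(0,1)$ with
\begin{equation}\label{weights}
e^{\ell_\pm(D)}=(1-\pi_\pm)e^{\ell_\pm(D_0)}+\pi_\pm e^{\ell_\pm(D_1)}.
\end{equation}
For $\theta\in(0,1)$ define $Y_0,Y_1\in\Pi$ by
\begin{equation}\label{shift}
\ell_\pm(Y_0)=\log\frac{1-\pi_\pm}{1-\theta},\qquad\ell_\pm(Y_1)=\log\frac{\pi_\pm}\theta.
\end{equation}
Then, for every $X$, the pair $[X,D]$ splits into $[X+Y_0,D_0]$ and $[X+Y_1,D_1]$.
\end{lemma}
\begin{proof}
The functions $\ell_\pm$ are coordinates on each plane parallel to $\Pi$. Join $X+Y_0$ to $X+Y_1$ within $X+\Pi$, and $X+Y_0+D_0$ to $X+Y_1+D_1$ within $X+D+\Pi$, by the curves on which $e^{\ell_+}$ and $e^{\ell_-}$ are affine. This defines two $dx^i$-segments. By \eqref{shift} and \eqref{weights},
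\begin{align*}
(1-\theta)e^{\ell_\pm(Y_0)}+\theta e^{\ell_\pm(Y_1)}&=1,\\
(1-\theta)e^{\ell_\pm(Y_0+D_0)}+\theta e^{\ell_\pm(Y_1+D_1)}&=e^{\ell_\pm(D)}.
\end{align*}
So the two curves pass through $X$ and $X+D$ at the parameter $\theta$.
\end{proof}

The weight $\pi_+$ in \eqref{weights} exists if $\ell_+(D)$ lies strictly between $\ell_+(D_0)$ and $\ell_+(D_1)$. It can be chosen freely if these three numbers are equal. The same holds for $\pi_-$. In particular, whatever the base, the following splittings of differences are possible.
\begin{enumerate}
\item[(A)] If $D\in\Pi$ and $|\ell_+(D)|,|\ell_-(D)|<\mu$, then $D$ splits into $\mu e_i$ and $-\mu e_i$. It also splits into $\mu\nu$ and $-\mu\nu$. Hence, if $f,f'$ are orthonormal vectors, one of which is some $e_i$, and $|\lambda|<\mu$, then $\lambda f$ splits into $\mu f'$ and $-\mu f'$.
\item[(B)] If $\lambda$ lies strictly between $0$ and $\mu$, then $\lambda e_3$ splits into $\frac\mu2(e_3+e_1)$ and $\frac\mu2(e_3-e_1)$. Indeed, for $i=3$ and $\nu=e_1$, the values of $(\ell_+,\ell_-)$ on these three vectors are $(\lambda,\lambda)$, $(\mu,0)$ and $(0,\mu)$.
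\end{enumerate}

We say that a pair \emph{reduces} to a set of pairs if it is the root of a finite binary tree of splittings whose leaves lie in that set. Put $w=(e_1-e_2)/\sqrt2$ and $E=\spn(e_1,e_2,e_3)$.

\begin{lemma}\label{contract}
For every $\lambda>0$ there is $\lambda'\in(0,\lambda)$ such that each pair $[X,\pm\lambda w]$ reduces to pairs of the form $[X',\pm\lambda'w]$ with $X'-X\in E$.
\end{lemma}
\begin{proof}
Choose $\kappa>1$ with $\kappa^5<\sqrt2$. We split the differences as follows, using (B) for the second arrow and (A) for the others:
\begin{align*}
\pm\lambda w\ &\longrightarrow\ \pm\kappa\lambda\,e_3\ \longrightarrow\ \frac{\kappa^2\lambda}{\sqrt2}\cdot\frac{\pm e_3\pm e_1}{\sqrt2}\ \longrightarrow\ \pm\frac{\kappa^3\lambda}{\sqrt2}\,e_2\\
&\longrightarrow\ \pm\frac{\kappa^4\lambda}{\sqrt2}\,e_3\ \longrightarrow\ \pm\frac{\kappa^5\lambda}{\sqrt2}\,w .
\end{align*}
All planes $\Pi$ that occur lie in $E$.
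\end{proof}

Repeating this contraction would let the base drift away. The next lemma uses the gain to bring the base back.

\begin{lemma}\label{return}
Let $0<\lambda'<\lambda$ and $X'-X\in E$. Then $[X',\pm\lambda'w]$ reduces to a set consisting of $[X,\pm\lambda w]$ and merged pairs, and at least one leaf is merged.
\end{lemma}
\begin{proof}
Let $D=\pm\lambda'w$ and $\kappa=(\lambda/\lambda')^{1/4}>1$. We first lower the first three coordinates of the base, and then raise them to those of $X$.

\textit{Step 1:} Apply Lemma \ref{split} with $i=3$, $\nu=e_1$, $D_0=D_1=D$, $\theta=\frac12$ and $\pi_-=1-\pi_+$. Both $Y_0$ and $Y_1$ have third coordinate $\frac12\log(4\pi_+\pi_-)$. For small $\pi_+$, the third coordinate of both new bases is therefore as negative as we wish.

\textit{Step 2:} Split each of the two new pairs with $i=1$, $\nu=e_2$, $D_0=0$, $D_1=\kappa D$ and $\theta=\frac12$. Here $\pi_-$ is determined by \eqref{weights}, but $\pi_+$ is free, since $\ell_+(D)=0$. One of the resulting pairs is merged. The base of the other is shifted by
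$$Y_1=\tfrac12\log(2\pi_+)\,(e_1+e_2)+\tfrac12\log(2\pi_-)\,(e_1-e_2).$$
For small $\pi_+$, its first two coordinates are thus also as negative as we wish.

\textit{Step 3:} For $i=1,2,3$ in turn, split the current difference $\kappa^iD$ into $D_0=0$ and $D_1=\kappa^{i+1}D$. We take $\nu=e_2$, $e_1$ and $w$ respectively, so that $D\in\Pi$, and we fix weights $\pi_\pm$ satisfying \eqref{weights}. Each time, one of the new pairs is merged. By \eqref{shift}, the base of the other is shifted by
$$Y_1=b_i+\log(1/\theta_i)\,e_i,$$
where $\theta_i\in(0,1)$ is free and $b_i\in E$ does not depend on $\theta_i$ or on the base.

The vectors $b_i$ can be fixed in advance. In Steps 1 and 2 we then arrange that each base $X''$ which enters Step 3 has the property that $X-X''-b_1-b_2-b_3\in E$ has three positive coordinates. Choose $\log(1/\theta_i)$ to be these coordinates. The pairs which are not merged then end at $[X,\kappa^4D]=[X,\pm\lambda w]$.
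\end{proof}

\begin{proof}[Proof of Theorem \ref{scheme thm}]
\textit{Step 1: The pairs $[X,\pm\lambda w]$.} Lemmas \ref{contract} and \ref{return} give two finite trees, with roots $[0,\lambda w]$ and $[0,-\lambda w]$. Each leaf is merged or equal to one of these roots, and each tree has a merged leaf. Declare the merged leaves terminal, and identify every other leaf with the corresponding root. This is a scheme. It depends only on $\lambda$ and involves only the first three coordinates. Adding $X$ to all bases gives a scheme containing $[X,\pm\lambda w]$.

\textit{Step 2: Arbitrary pairs.} In suitable linear coordinates, $(A^1,A^2)=[0,D]$. Let $R\geq\max\{1,|D|\}$, and choose a unit vector $\nu\perp e_3$ with $D\in\spn(e_3,\nu)$. Then $|\ell_\pm(D)|\leq\sqrt2R$. By (A), with $\theta=\frac12$, we split $D$ into $\pm2Re_3$, and each of these into $\pm3Rw$. The weights are bounded away from $0$ and $1$ in terms of $R$, so the shifts \eqref{shift} are bounded in terms of $R$. To each of the four leaves we attach a scheme from Step 1 with $\lambda=3R$.

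Along a segment, $\ell_\pm$ stay between their values at the endpoints. Hence every metric $A$ on an edge of the resulting scheme satisfies $c(R)^{-1}A^1\leq A\leq c(R)A^1$, where $c(R)$ depends only on $R$. This proves the required bounds for $m=2$. If $A^1=h$ and $|A^2-h|\leq\frac12$, we can take $R=1$.

\textit{Step 3: Tuples.} We use induction on $m$. Take a scheme for $(A^1,\ldots,A^{m-1})$, and append the constant component $A^m$ to all its tuples and edges. Each formerly terminal vertex now carries a tuple $(B,\ldots,B,A^m)$, with $B$ of controlled fairness. Attach to it a scheme for the pair $(B,A^m)$, with the first component repeated $m-1$ times.

\textit{Step 4: Short edges.} For each non-terminal vertex $v$, choose a fine partition $0=s_0<\ldots<s_J=1$ which contains $\theta_v$. Let $s_0$, $\theta_v$ and $s_J$ correspond to $v_0$, $v$ and $v_1$, and introduce a new vertex carrying $\bgamma_v(s_l)$ for each other $s_l$. For $0<l<J$, give the vertex at $s_l$ the vertices at $s_{l-1}$ and $s_{l+1}$ as successors, and the reparametrized curve $\bgamma_v|_{[s_{l-1},s_{l+1}]}$ as its edge. Terminal vertices can still be reached from every vertex. For fine partitions, all oscillations are at most $\rho$.
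\end{proof}

\section{Construction of the Solutions}\label{constr sec}
\begin{proof}[Proof of Theorem \ref{thm main}]
Let $\Lambda_1$ be given by Theorem \ref{scheme thm} and put $\Lambda=2\Lambda_1$. Let $\rho,\delta>0$ be small numbers which will be fixed at the end. All schemes below have edges with the bounds $\Lambda_1$ and $\rho$ of Theorem \ref{scheme thm}.

\textit{Step 1: States.} A \emph{state} consists of regular solutions $\bg=(g^1,\ldots,g^m)$ on $M\times[0,T]$, a scheme, and finitely many disjoint open sets which cover $M$ up to a null set. These sets are
\begin{itemize}
\item a set $Z$ on which $\bg(\cdot,0)$ is merged,
\item a set $W'\subset W$ on which all $g^j(\cdot,0)$ are $\Lambda_0$-fair,
\item \emph{patches} $U\subset W$, each with a non-terminal vertex $v$ and a smooth function $s:U\to(0,1)$ such that $\bg(\cdot,0)=\bgamma_v\circ s$ on $U$.
\end{itemize}
We start with $\bg_0=(\bar g^1,\ldots,\bar g^m)$, $Z=M\setminus\overline W$, $W'=W$, the empty scheme and no patches. If $\bg(\cdot,0)\equiv\bA_v$ on an open set, then \emph{assigning} this set to $v$ means adding it to $Z$ if $v$ is terminal, and making it a patch with $s\equiv\theta_v$ otherwise.

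We change states by two kinds of moves. In the $k$-th move we apply Lemma \ref{insert} to each $g^j$, with $2^{-k}\delta$ in place of $\delta$, using the same cubes and the same $N$ for all $j$. The cubes are disjoint from $Z$.

Each cube $Q$ comes with its centre $x_Q$, a smaller concentric closed cube $Q'$, and a smooth function $\chi:Q\to[0,1]$ which vanishes near $\partial Q$ and satisfies $\{\chi=1\}=Q'$. Any proportion less than one of a bounded open set can be covered by such cubes $Q'$, with the cubes $Q$ disjoint, arbitrarily small, and contained in a fixed compact subset.

\textit{Step 2: Flattening.} For cubes $Q\subset W'$ put
$$H^j(x,y,\tau)=(1-\chi(x))\,g^j(x,0)+\chi(x)\,g^j(x_Q,0).$$
These metrics are $\Lambda_0$-fair. They satisfy (a) and (b) of Lemma \ref{insert}, and also (c) if the cubes are small. The new initial tuple is constant on each $Q'$. Add a scheme containing this tuple to the current scheme, assign the interior of $Q'$ to the corresponding vertex, and remove $Q'$ from $W'$. One such move makes $|W'|$ as small as we wish.

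\textit{Step 3: Laminating.} In each patch $(U,v,s)$ choose cubes $Q$ such that the $Q'$ cover at least three quarters of $U$. Let $\xi$ be the covector of $\bgamma_v$. For each $Q$ choose a smooth function $\varphi:\R/\Z\to[0,1]$ with mean value $s(x_Q)$, such that $\varphi^{-1}(0)$ and $\varphi^{-1}(1)$ are closed arcs of total length at least $\frac34$. Put
$$S_0(x,y)=(1-\chi(x))\,s(x)+\chi(x)\,\varphi(y).$$
Let $S^j(x,\cdot,\cdot)$ solve \eqref{scalar} for the segment $\gamma^j_v$ with initial value $S_0(x,\cdot)$, and let $H^j=\gamma^j_v\circ S^j$.

The diffusion coefficient depends on $j$. By Lemma \ref{exact}, however, all $S^j$ converge as $\tau\to\infty$ to the same function $(1-\chi)s+\chi s(x_Q)$. This function is uniformly close to $s$ if the cubes are small. So (a), (b) and (c) of Lemma \ref{insert} hold. The new initial tuple on $U$ is $\bgamma_v\circ\tilde s$, where $\tilde s(x)=S_0(x,N\xi\cdot x)$ on the cubes and $\tilde s=s$ elsewhere.

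For $b=0,1$, the set $\{\tilde s=b\}$ is the union of the sets $\{x\in Q':\varphi(N\xi\cdot x)=b\}$. It is thus a finite union of compact convex polytopes, and its boundary is a null set. We assign its interior to the successor $v_b$. The open set $\{0<\tilde s<1\}$ remains a patch for $v$, with the function $\tilde s$. This defines a new state.

\textit{Step 4: Repeated laminating exhausts the patches.} Consider the Markov chain on the scheme which moves from a non-terminal vertex $v$ to $v_1$ with probability $\theta_v$, and to $v_0$ otherwise. The scheme is finite and a terminal vertex can be reached from every vertex. So the expected number $\psi(v)$ of steps needed to reach a terminal vertex is finite. It vanishes at terminal vertices, and at all others
$$\psi(v)=1+(1-\theta_v)\psi(v_0)+\theta_v\psi(v_1).$$
Let $\mu$ be the total measure of the patches, and put
$$I=\sum_{(U,v,s)}\int_U\big(1+(1-s)\psi(v_0)+s\psi(v_1)\big)\,dx\geq0.$$
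After a laminating move, the integrand on a set assigned to $v_b$ equals $\psi(v_b)$. Hence $I$ changes by
$$\sum_{(U,v,s)}\Big(\big(\psi(v_1)-\psi(v_0)\big)\int_U(\tilde s-s)\,dx-\big|\{\tilde s=0\}\cup\{\tilde s=1\}\big|\Big).$$
As $N\to\infty$, the integral over a cube $Q$ tends to $\int_Q\chi\,(s(x_Q)-s)\,dx$, and the sum of the measures tends to a limit of at least $\frac9{16}\mu$. For small cubes and large $N$, the move therefore decreases $I$ by at least $\mu/2$. Since $I\geq0$, finitely many laminating moves make $\mu$ as small as we wish.

\textit{Step 5: The limit.} We alternate between one flattening move and finitely many laminating moves. This produces states with solutions $\bg_k=(g^1_k,\ldots,g^m_k)$ and increasing sets $Z_k$ such that $|M\setminus Z_k|\to0$. On $Z_k$, the initial metrics $g^j_l(\cdot,0)$ with $l\geq k$ depend neither on $j$ nor on $l$. They define a metric $g_0$ on $Z_\infty=\bigcup_kZ_k$, which is locally constant on $Z_\infty\cap W$. We extend $g_0$ by $\bar g^1(\cdot,0)$ to the remaining null set.

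By Lemma \ref{insert}(i), $g^j_k$ converges to a limit $g^j$, uniformly on $M\times[t,T]$ for each $t>0$ and uniformly on each $Z_l\times[0,T]$. Therefore $g^j(x,t)\to g_0(x)$ as $t\searrow0$, for all $x\in Z_\infty$ and all $j$.

By Lemma \ref{insert}(ii), every value of $g^j_k$ is within distance $\delta$ of a $\Lambda_1$-fair metric. So $g^j_k$ is $\Lambda$-fair if $\delta$ is small. Moreover, for all $k$,
\begin{equation}\label{summed}
|g^j_k-\bar g^j|\leq\delta\ \text{ on }M\times[\delta,T],\qquad\omega(g^j_k,t)\leq\max\{\omega(\bar g^j,t),\rho\}+3\delta.
\end{equation}

\textit{Step 6: Derivative bounds.} Given $\rho\leq\eta_0(n,\Lambda)/2$, choose $t_1\in(0,T]$ such that
$$\omega(\bar g^j,t)\leq\rho\quad\text{and}\quad t^{1/2}|\partial\bar g^j|+t|\partial^2\bar g^j|\leq\ep/2\qquad\text{for }t\leq t_1.$$
Let $\delta\leq\min\{\rho/3,\,t_1/2,\,\ep\}$. By \eqref{summed} and Lemma \ref{interior},
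$$t^{l/2}|\partial^lg^j_k|\leq c(n,\Lambda,l)\,\rho^{1/2}\qquad\text{for }0<t\leq t_1,\ l\geq1.$$
We fix $\rho$ so small that this gives the estimate in (ii) for $g^j_k$ and $t\leq t_1$.

On $M\times[t_1/2,T]$, $g^j_k$ is within distance $\delta$ of the uniformly continuous family $\bar g^j$. So Lemma \ref{interior} applies on cylinders of a fixed radius. It bounds all derivatives of $g^j_k$ on $M\times[t_1,T]$, independently of $k$ and $\delta$. By interpolation, the first two derivatives of $g^j_k-\bar g^j$ are at most $c\,\delta^{1/2}$ there. For small $\delta$, the estimate in (ii) follows on all of $(0,T]$.

These bounds are uniform in $k$. So the convergence $g^j_k\to g^j$ is smooth for $t>0$, and $g^j$ is a $\Lambda$-fair uniformly Euclidean solution with initial metric $g_0$ which satisfies (i), (ii) and (iii).
\end{proof}

\begin{remark}\label{absolute}
Suppose that $m=2$, $\bar g^1\equiv h$ and $|\bar g^2-h|\leq\frac12$. Flattening only forms convex combinations. So all pairs to which Theorem \ref{scheme thm} is applied have the form $(h,A)$ with $|A-h|\leq\frac12$. In this case $\Lambda$ is an absolute constant.
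\end{remark}

\section{Convergence and Integral Estimates}\label{conv sec}
\begin{proof}[Proof of Theorem \ref{thm one}]
Let $\eta>0$ be small. Take $\bar g^1\equiv h$. Let $\bar g^2$ be the regular solution starting from a smooth non-flat metric which equals $h$ outside the unit ball $W$ and is within distance $\eta$ of $h$. By Lemma \ref{stability}(b), $|\bar g^2-h|\leq\eta$ for all times. By Lemma \ref{interior}, $t^{l/2}|\partial^l\bar g^2|\leq c(n,l)\eta^{1/2}$. Choose $T>0$ such that $\bar g^2(T)$ is not flat.

Apply Theorem \ref{thm main} and Remark \ref{absolute} with some $\ep'\leq\min\{\eta,T/2\}$ in place of $\ep$. The metrics $g^j(T)$ are regular, and $|g^j-h|\leq2\eta$ for $T/2\leq t\leq T$. By Lemma \ref{stability}(b), both solutions extend to all $t>T$ with the same bound. We use Theorem \ref{thm main}(ii) for $t\leq T$ and Lemma \ref{interior} for $t\geq T$ to obtain
$$t^{1/2}|\partial g^j|+t|\partial^2g^j|\leq c(n)\,\eta^{1/2}\qquad\text{for all }t>0.$$
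Lemma \ref{interior} also bounds the higher derivatives for $t\geq T$. As $|\Rm|\leq c(n,\Lambda)(|\partial^2g|+|\partial g|^2)$, claim (i) holds for small $\eta$.

Next we show that $g^j(x,T)\to h$ as $|x|\to\infty$. Let $g$ be one of the regular approximating solutions from Theorem \ref{thm main}(iii). Its derivatives are bounded, so \eqref{parabolic} gives
$$(\partial_t-g^{ab}\partial_a\partial_b)|g-h|^2\leq c|g-h|^2,$$
with $c$ depending on $g$. At $t=0$ we have $g=h$ outside $W$. Comparison with $c\,e^{ct-x\cdot\nu}$, for all unit vectors $\nu$ and a larger $c$, yields $|g(x,T)-h|^2\leq c\,e^{-|x|}$. Thus $g^j(T)-h$ is a uniform limit of tensors which vanish at infinity. By \cite[Theorem 1.3]{SSS}, a solution which stays sufficiently close to $h$, and whose initial metric tends to $h$ at infinity, converges to $h$ uniformly with all derivatives. Applied from time $T$ on, this proves (ii).

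For small $\ep'$, Theorem \ref{thm main} gives $\sup|\Rm(g^1(T))|<\sup|\Rm(g^2(T))|$. So the two metrics are not isometric at time $T$. The associated Ricci flows are complete and have bounded curvature on compact subintervals of $(0,\infty)$. Such flows are determined by any one time slice, both forwards \cite{CZ} and backwards \cite{Kotschwar} in time. This proves (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor torus}]
We may assume that $\ep$ is small. Apply Theorem \ref{thm main} to the static solutions $\bar g^j\equiv A^j$ with $T=1$. By Lemma \ref{stability}(b), $g^j$ extends to all times and stays within distance $\ep$ of $A^j$ for $t\geq1$. Lemma \ref{interior} shows that $|\partial^lg^j|\leq c\,t^{-l/2}$. In particular, the oscillation of $g^j(t)$ over the torus tends to zero. Applying Lemma \ref{stability}(b) from time $t$ on, with $A=g^j(x,t)$ for some $x$, we see that $g^j(t)$ converges to a constant metric.
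\end{proof}

Finally, we verify that our solutions belong to the space of Koch and Lamm. The norm of $g-h$ in $X_\infty$ is controlled by $\sup|g-h|$, by $\sup t^{1/2}|\partial g|$, and by the constant in the following Carleson estimate.

\begin{lemma}\label{carleson}
Every smooth $\Lambda$-fair solution to \eqref{hflow} on $\R^n\times(0,R^2]$ satisfies
$$\int_0^{R^2}\int_{B_R(x)}|\partial g|^2\leq c(n,\Lambda)\,R^n\qquad\text{for all }x\in\R^n.$$
\end{lemma}
\begin{proof}
Let $f=\tr_hg^{-1}$. The Christoffel symbols control $\partial g$, so \eqref{inverse} gives $(\partial_t-g^{ab}\partial_a\partial_b)f\leq-\beta|\partial g|^2$ for some $\beta=\beta(n,\Lambda)\in(0,\Lambda^{-1}]$. Hence $u=e^{Kf}$ satisfies
$$(\partial_t-g^{ab}\partial_a\partial_b)u\leq-\beta Ku|\partial g|^2-\beta K^2u|\partial f|^2.$$
Let $\zeta$ be a cut-off function supported in $B_{2R}(x)$, with $\zeta=1$ on $B_R(x)$ and $|\partial\zeta|\leq2/R$. Integrating by parts,
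$$\int\zeta^2g^{ab}\partial_a\partial_bu\leq cK\int u\,|\partial f|\,\big(\zeta^2|\partial g|+\zeta|\partial\zeta|\big).$$
For large $K=K(n,\Lambda)$, Young's inequality gives
$$\frac d{dt}\int\zeta^2u+\frac{\beta K}2\int\zeta^2u|\partial g|^2\leq c\int u|\partial\zeta|^2.$$
As $1\leq u\leq c(n,\Lambda)$, integration in time proves the claim.
\end{proof}

\appendix
\section{Uniqueness in Two Dimensions}\label{2d sec}
We use the following theorem of Topping and Yin \cite[Theorem 1.1]{TY2}. Two smooth complete conformal Ricci flows on a Riemann surface coincide if their area measures converge weakly, as $t\searrow0$, to the same non-atomic Radon measure.

\begin{proof}[Proof of Theorem \ref{thm 2d}]
After lifting, we may assume that $M=\R^2$. Let $g^1,g^2$ be the two solutions, and let $\Phi^j_t$ be the flow of $-V(g^j)$ with $\Phi^j_T=\mathrm{id}$. Since $|V|\leq c\,t^{-1/2}$, there are maps $\Phi^j_0$ with
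\begin{equation}\label{sqrt}
|\Phi^j_t-\Phi^j_0|\leq c\sqrt t.
\end{equation}
The Ricci flow $\tilde g^j(t)=(\Phi^j_t)^*g^j(t)$ is complete and stays in the conformal class of $g^j(T)$. Let $\Sigma^j$ be the corresponding Riemann surface. Then $\Psi^j_t=(\Phi^j_t)^{-1}:(\R^2,g^j(t))\to\Sigma^j$ is conformal. As $g^j$ is uniformly fair, the maps $\Phi^j_t$ are uniformly quasiconformal with respect to $h$.

We now use standard compactness properties of quasiconformal maps, see \cite{AIM}. The limit $\Phi^j_0$ is at bounded distance from the identity. It is therefore non-constant, and hence a quasiconformal homeomorphism of $\R^2$. The inverses $\Psi^j_t$ converge locally uniformly to its inverse $\Psi^j_0$. The Beltrami coefficient of $\Psi^j_t:\R^2\to\Sigma^j$ is that of the metric $g^j(t)$, and it converges almost everywhere to that of $g_0$. It follows that $\Psi^1_0$ and $\Psi^2_0$ both have the Beltrami coefficient of $g_0$. So $\Theta=\Psi^2_0\circ\Phi^1_0:\Sigma^1\to\Sigma^2$ is biholomorphic.

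By dominated convergence, the area measure of $\tilde g^j(t)$ converges weakly to the push-forward of the area measure of $g_0$ under $\Psi^j_0$. Thus $\tilde g^1$ and $\Theta^*\tilde g^2$ have the same non-atomic initial measure, and they coincide by the theorem of Topping and Yin.

By \eqref{heat}, the components of $\Phi^1_t$ and of $\Phi^2_t\circ\Theta$ now solve the heat equation along $\tilde g^1$. Hence $u=(\Phi^2_t\circ\Theta-\Phi^1_t)\circ\Psi^1_t$ solves $\partial_tu=(g^1)^{ab}\partial_a\partial_bu$. Since $\Phi^2_0\circ\Theta=\Phi^1_0$, \eqref{sqrt} gives $|u|\leq c\sqrt t$. The maximum principle yields $u\equiv0$. Therefore
$$g^2(t)=(\Phi^2_t\circ\Theta)_*\tilde g^1(t)=(\Phi^1_t)_*\tilde g^1(t)=g^1(t),$$
as claimed.
\end{proof}

\end{document}
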